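\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Growth of GGS groups and other spinal groups]{On the growth of GGS groups and other spinal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a GGS group acting on the $p$-regular rooted tree, for $p$ an odd prime, has intermediate growth if its defining vector is not constant, and exponential growth otherwise. In particular, the Gupta--Sidki groups have intermediate growth. We also prove that, for every prime $p$, all Grigorchuk and \v{S}uni\'c groups acting on this tree have subexponential growth.
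\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group has intermediate growth if its balls grow faster than every polynomial and more slowly than every exponential. Milnor \cite{Milnor} asked whether this can happen, and Grigorchuk \cite{Gri84,Gri85} found the first examples among groups acting on rooted trees. His argument, extended by Bartholdi and \v{S}uni\'c \cite{BS}, shows that passing to the sections on a suitable level shortens every long word by a definite proportion.

For many spinal groups no such shortening is available. The first of them to be treated was the Fabrykowski--Gupta group \cite{FG85,FG91}, for which Bartholdi and Pochon \cite{BP} gave a complete proof by counting the elements that are never shortened. Francoeur \cite{Francoeur} refined their criterion and applied it to the groups of the ternary tree whose directed generators have the form $b=(\omega_0(b),1,b)$. He proved subexponential growth provided that, for some $l$, infinitely many blocks of $l$ consecutive homomorphisms $\omega_i$ have no common kernel. This covers the \v{S}uni\'c groups \cite{Sunic} of degree $3$, but not those of higher degree.

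The GGS groups \cite{BGS}, which include the torsion groups of Gupta and Sidki \cite{GS}, have also resisted these methods. Apart from the Fabrykowski--Gupta group, we know of no complete determination of the growth of any of them in odd prime degree. The Gupta--Sidki group is among the examples of the preprint \cite{Bar02} on intermediate growth. We make no use of that preprint, whose examples also include the recursion $b=(a,a,b)$, shown below to give exponential growth.

We prove two results. Theorem \ref{thm:one} extends Francoeur's theorem to every prime degree and removes its hypothesis on blocks. It applies to all \v{S}uni\'c groups and all Grigorchuk groups, torsion or not. Theorem \ref{thm:GGS} determines the growth type of every GGS group of odd prime degree: it is exponential for a constant defining vector and intermediate for all others. Our arguments give no explicit upper bound on the growth function, and they do not classify all spinal groups.

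Instead of counting incompressible elements, we suppose that the growth is exponential and study a random geodesic of maximal entropy. Two adjacent segments of length $n$ of this geodesic share only $o(n)$ information. On the other hand, the absence of cancellation in deep sections forces them to share a linear amount. We use the inverted orbits of Bartholdi and Erschler \cite{BE}, configurations of germs as in the work of Erschler \cite{Erschler}, and labelled graphs in the manner of Stallings \cite{Stallings}.

Section \ref{sec:prelim} sets up the notation and constructs the random geodesic. Section \ref{sec:one} proves the extension of Francoeur's theorem. In Section \ref{sec:regular} we study the subgroups of GGS groups whose germs at fixed points are trivial, and in Section \ref{sec:GGS} we use them to determine the growth of GGS groups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rooted trees}

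Let $p$ be a prime and $T$ the tree of finite words over $\F_p$. Automorphisms act on the right. The section $g|_v$ is defined by $(vw)g=(vg)(w\,g|_v)$, so that $(gg')|_v=g|_v\,g'|_{vg}$. For $H\le\Aut T$, put
\[H_v=\{g|_v \mid g\in H,\ vg=v\}.\]
Let $a$ be the automorphism adding $1$ to the first digit, and let $A=\langle a\rangle$. Every element $g$ of the groups below acts on the first level as a power $a^{\alpha(g)}$, and so do its sections. Hence $(w+j)g=wg+j$, where $w+j$ is obtained by adding $j$ to the last digit of $w$. We write $o=000\dots$, and $O$ for the set of eventually zero infinite words.

An automorphism $u$ is \emph{transitive} if $\langle u\rangle$ is transitive on every level. Then $u^{p^m}$ fixes level $m$ and has transitive sections there. Moreover, the boundary of $T$ can be identified with $\ZZ_p$ so that $u$ is $x\mapsto x+1$. The centraliser of $u$ therefore consists of translations and is abelian.

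\subsection{Spinal groups and word growth}

Fix a non-zero vector $\epsilon=(\epsilon_1,\dots,\epsilon_{p-1})$ over $\F_p$ and a non-zero finite $\F_p$-vector space $B$. Fix also non-zero linear forms $\lambda_0,\lambda_1,\dots$ on $B$ such that every tail of this sequence spans $B^*$. For $b\in B$, define automorphisms $b^{(\nu)}$ fixing the first level by
\[b^{(\nu)}|_0=b^{(\nu+1)},\qquad b^{(\nu)}|_j=a^{\epsilon_j\lambda_\nu(b)}\quad(j\ne0).\]
Let $G_\nu=\langle a,\ b^{(\nu)}\ (b\in B)\rangle$. We drop the superscripts and write $B$ multiplicatively. Two cases will concern us.
\begin{itemize}
\item For $\epsilon=(1,0,\dots,0)$ we obtain the spinal groups \emph{with one active position}. They include the groups of \cite{Gri84,Gri85,Sunic}. For $p=3$ they form the family studied in \cite[Section 4]{Francoeur}.
\item For $p$ odd, $B=\F_p$ and $\lambda_\nu=\mathrm{id}$, all the $G_\nu$ equal the \emph{GGS group} $\langle a,b\rangle$ with \emph{defining vector} $\epsilon$. The vector $(1,-1,0,\dots,0)$ gives the Gupta--Sidki $p$-group.
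\end{itemize}

Let $S=\{a^ib\mid i\in\F_p,\ 1\neq b\in B\}$. The length $\ell(g)$ is the least $n$ such that $g=s_1\cdots s_na^i$ with $s_k\in S$. Let $\gamma_\nu(n)$ be the number of elements of $G_\nu$ of length at most $n$, and put
\[h_\nu=\lim_{n\to\infty}\tfrac1n\log\gamma_\nu(n),\qquad h^*=\sup_\nu h_\nu<\infty.\]
The group $G_\nu$ has subexponential growth exactly when $h_\nu=0$.

\subsection{Inverted orbits}

Let $s_1\cdots s_n$ be a word over $S$, read in $G_0$. Write $b_k$ for the $B$-part of $s_k$, and put
\[g_k=s_1\cdots s_k,\qquad \xi_k=og_k^{-1}\in O.\]
The index $k$ \emph{lies below} a vertex $v$ if $v$ is a prefix of $\xi_k$. The number of indices of an interval $I$ lying below $v$ is denoted by $n_I(v)$, or by $n(v)$ for the whole word.

If $v$ is not the root, the section of $s_k$ at $vg_{k-1}$ is
\begin{equation}\label{eq:sections}
\begin{cases}
b_k&\text{if $k$ lies below $v$},\\
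a^{\epsilon_j\lambda_{|v|-1}(b_k)}&\text{if $k$ lies below $v-j$, with $j\ne0$},\\
1&\text{otherwise.}
\end{cases}
\end{equation}
Multiplying together only the adjacent powers of $a$, we obtain the \emph{section word} $t_1\cdots t_{n(v)}a^i$ at $v$, with $t_k\in S$. It represents $g_n|_v$.

Let $k<k'$ be consecutive among the indices below $v$, and let $a^ib_{k'}$ be the letter contributed by $k'$ to the section word. Then $\xi_kg_k=(vg_k)o$ and $\xi_{k'}g_k=(vg_k)(-i)o$. Hence
\begin{equation}\label{eq:merge}
k,k'\text{ lie below the same child of }v\iff i=0\iff\xi_k=\xi_{k'}.
\end{equation}
Applying this to geodesic words gives $\sum_{x\in\F_p}\ell(g|_x)\le\ell(g)$ and $\ell(g|_x)\le\lceil\ell(g)/2\rceil$. We call a word \emph{separated} if the $\xi_k$ are distinct. For such a word,
\begin{equation}\label{eq:half}
n_I(vx)-1\le\tfrac12\,(n_I(v)-1)\qquad\text{whenever } n_I(v)\geq 1.
\end{equation}

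Define the \emph{length reduction} of $g$ by
\[r_m(g)=\ell(g)-\sum_{|v|=m}\ell(g|_v),\qquad r(g)=\lim_{m\to\infty} r_m(g).\]
The sequence $r_m(g)$ is non-decreasing, and $r(g)=0$ means that $g$ is incompressible in the sense of \cite{Francoeur}. By \eqref{eq:merge}, the sum above is at most the number of distinct $\xi_k$ when $m$ is large. Thus a geodesic word for an incompressible element is separated.

\subsection{Random geodesics}

We write $H$ for Shannon entropy and $\mathrm I$ for mutual information. For a process $(s_k)_{k\in\ZZ}$, we define $g_k$ and $\xi_k$ for all $k$ by $g_0=1$ and $g_k=g_{k-1}s_k$, and we put $H_n=H(s_1,\dots,s_n)$.

\begin{lemma}\label{lem:random}
Suppose that $h_\nu>0$. There is a stationary process $(s_k)_{k\in\ZZ}$ with values in $S$ whose finite subwords are geodesic in $G_\nu$, and such that
\[h_\nu n\le H(g_n)=H_n\le h_\nu n+o(n),\qquad \EE\,r(g_n)\le(1-h_\nu/h^*)\,n.\]
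\end{lemma}
\begin{proof}
Order $S$, and consider the geodesic words that are lexicographically first among the words with the same length and product. This language is closed under taking subwords, embeds in $G_\nu$, and has exponential growth rate $h_\nu$. By the variational principle \cite{Walters}, the subshift it defines carries an invariant probability measure of entropy $h_\nu$. This gives the first assertion.

Fix $m$ and $\delta>0$. An element is determined by its action and its sections on level $m$. So at most $C(n+1)^{p^m}e^{(h^*+\delta)(n-r)}$ elements of length $n$ have $r_m=r$, where $C$ does not depend on $n$ or $r$. Hence
\[h_\nu n\le H(g_n)\le O(\log n)+(h^*+\delta)\big(n-\EE\,r_m(g_n)\big).\]
Since $r_m$ is superadditive along geodesics, $\EE\,r_m(g_n)$ is superadditive in $n$. It is therefore at most $(1-h_\nu/h^*)n$ for every $n$. Now let $m\to\infty$.
\end{proof}

\section{Growth of spinal groups with one active position}\label{sec:one}

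In this section $\epsilon=(1,0,\dots,0)$. By \eqref{eq:sections}, the powers of $a$ in the section word at $vz$ come only from the indices below $v(z-1)$. This forces neighbouring vertices to alternate, a phenomenon that for $p=3$ underlies \cite{BP} and \cite{Francoeur}.

\subsection{Alternation}

The \emph{$(v,z)$-list} of an interval is the increasing list of its indices lying below $vz$ or $v(z-1)$. A \emph{repeat at $v$} is a pair of consecutive terms of one of these lists that lie below the same child of $v$.

\begin{lemma}\label{lem:repeat}
Consider a geodesic word of length $n$ with product $g$, and a level $q$.
\begin{enumerate}
\item There are at most $2r(g)+p^{q+1}$ repeats at the vertices of level $q$.
\item $\sum_{|u|=q}|n(u)-np^{-q}|\le p^{q+2}+3p\,r(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_z$ and $\rho'_z$ count the repeats of the $(v,z)$-list below $vz$ and below $v(z-1)$ respectively. The numbers of runs of the two kinds are $n(vz)-\rho_z$ and $n(v(z-1))-\rho_z'$, and they differ by at most $1$. Summing over $z$ gives $\sum\rho_z'\le\sum\rho_z+p$. Also $\ell(g|_{vz})\le n(vz)-\rho_z$. This proves (1).

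For $v$ the root, the same count gives $\ell(g|_z)\le n(z-1)+1$, that is,
\[n(z)\le n(z-1)+1+\big(n(z)-\ell(g|_z)\big).\]
Going around $\F_p$, we see that any two of the $n(z)$ differ by at most $p+r_1(g)$. Hence $|\ell(g|_z)-\ell(g)/p|\le p+2r_1(g)$. Applying this to all sections above level $q$ yields
\[\sum_{|u|=q}|\ell(g|_u)-np^{-q}|\le p^{q+2}+2p\,r(g).\]
Finally, the numbers $n(u)-\ell(g|_u)$ are non-negative and have sum at most $r(g)$.
\end{proof}

\subsection{Records}

Let $\Lambda$ be a subspace of $B^*$. The \emph{$\Lambda$-record} of a word on level $m$ consists of its action on level $m$ and its section words there, each $b\in B$ being replaced by the function $\lambda\mapsto\lambda(b)$ on $\Lambda$. No cancellation is performed. The records of two words determine the record of their concatenation. So, for a stationary process, the entropy of the record of $s_1\cdots s_n$ is subadditive in $n$. Let $e_m(\Lambda)$ be its limit, or equivalently its infimum, after division by $n$. By \eqref{eq:sections},
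\begin{equation}\label{eq:record}
e_m(\Lambda+\Lambda')\le e_m(\Lambda)+e_m(\Lambda'),\qquad e_{m+1}(\Lambda)\le e_m(\Lambda)\ \text{ if }\lambda_m\in\Lambda.
\end{equation}

\begin{prop}\label{prop:record}
For every $\theta>0$ there is $\eta>0$, depending only on $\theta$, $p$ and $|B|$, with the following property. If a stationary process of geodesic words in $G_0$ satisfies $\EE\,r(g_n)\le\eta n$ for all $n$, then $e_m(\langle\lambda_m\rangle)\le\theta$ for all large $m$.
\end{prop}
\begin{proof}
We attach to each moment a state that can be read both from the past and from the future, and therefore has small entropy. We then recover the record of an interval from the states at its two ends.

Choose an integer $L$, then $j$ with $2^j\ge2L$, then an integer $R\geq L$, and finally $\eta$. For large $m$, put $q=m-j$, $n=Lp^q$ and $N=Rp^q$. Implied constants depend only on $p$ and $|B|$.

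Call a vertex $u$ of level $q$ \emph{orderly} if
\begin{itemize}
\item each of $(-N,0]$, $(0,N]$ and $(n,n+N]$ has at least $R/2$ indices below $u$;
\item $(-N,n+N]$ has no repeat at $u$ or at its descendants down to level $m+1$.
\end{itemize}
Repeats in a subinterval remain repeats in a longer interval. So stationarity and Lemma \ref{lem:repeat}(1) show that an interval of length $n'$ has on average at most $2\eta n'$ repeats on each level. Together with Lemma \ref{lem:repeat}(2), this bounds the expected proportion of vertices that are not orderly by $\delta=O(1/R+jR\eta)$. We arrange that $\delta\le p^{-j-3}$.

If there is no repeat at $v$, then $n_I(vz)\ge n_I(v)/p-p$. Thus, for $R$ large enough, every descendant of an orderly vertex down to level $m+2$ has an index below it in each of the three intervals above.

For $q\le|v|\le m+1$, let $P_v$ be the set of $z$ such that the $(v,z)$-list of $(0,N]$ begins below $vz$. Let $P_v^-$ be the set of $z$ such that the $(v,z)$-list of $(-N,0]$ ends below $v(z-1)$. The families $\Pi=(P_v)$ and $\Pi^-=(P^-_v)$ are functions of these two subwords, and they agree below every orderly vertex. Given $\Pi^-$, we can specify $\Pi$ by naming the vertices of level $q$ below which they differ, and giving $p^{j+3}$ bits for each. Hence
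\[H(\Pi)=\mathrm I(\Pi;\Pi^-)+H(\Pi\mid\Pi^-)\le(2H_N-H_{2N})+2p^q=o(N)+2p^q.\]
Let $\Pi'=(P'_v)$ be defined like $\Pi$ from the word $s_{n+1}\cdots s_{n+N}$. It has the same entropy.

Put $I=(0,n]$. Let $u$ be orderly, and let $v$ be $u$ or a descendant of level at most $m+1$. For $0\le k\le n$, let $P_v(k)$ be the set of $z$ such that the $(v,z)$-list of $(k,n+N]$ begins below $vz$. When $k$ lies below $vz$, alternation shows that $P_v(k)$ is obtained from $P_v(k-1)$ by replacing the element $z$ with the non-element $z+1$. Other indices leave the set unchanged. Its cardinality $\kappa$ is therefore constant. We have $0<\kappa<p$, because the next index below $v$ exhibits an element and a non-element. Since $P'_{vg_n}=P_v(n)+\alpha(g_n|_v)$, we obtain in $\F_p$
\[\sum_{z\in P'_{vg_n}}z-\sum_{z\in P_v}z=n_I(v)+\kappa\,\alpha(g_n|_v).\]
Alternation also gives
\[n_I(v(z-1))-n_I(vz)=\one_{P_v(n)}(z)-\one_{P_v}(z).\]
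So $\Pi$, $\Pi'$, $vg_n$ and $n_I(v)$ determine $\alpha(g_n|_v)$, and then the images and the counts of the children of $v$. By induction, $\Pi$, $\Pi'$, $ug_n$ and $n_I(u)$ determine all these data below $u$, for $|v|\le m+1$.

Suppose moreover that $n_I(u)\le2L$. In the absence of repeats, consecutive indices below a vertex lie below different children. So each descendant $v$ of level $m$ has $n_I(v)\le1$. Its section word is either $a^{\alpha(g_n|_v)}$ or of the form $a^iba^{i'}$. In the second case, the index lies below the child $v(-i)$, and
\[i+i'=\alpha(g_n|_v),\qquad \lambda_m(b)=\alpha(g_n|_{v(1-i)}).\]
Thus the $\langle\lambda_m\rangle$-record below $u$ is determined.

Call $u$ \emph{exceptional} if it is not orderly or if $n_I(u)>2L$. By Lemma \ref{lem:repeat}(2), the expected number of indices of $I$ below exceptional vertices is $O(p^q+(\delta+\eta)n)$. The record of $I$ is determined by $\Pi$, $\Pi'$, the action of $g_n$ on level $q$, the counts $n_I(u)$, the set of exceptional vertices and their section words. Its entropy is thus $O(p^q\log L+(\delta+\eta)n)+o(N)$. Dividing by $n$, we get
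\[\limsup_{m\to\infty}e_m(\langle\lambda_m\rangle)=O\Big(\frac{\log L}L+\delta+\eta\Big),\]
which is less than $\theta$ for a suitable choice of $L$, $R$ and $\eta$.
\end{proof}

\begin{thm}\label{thm:one}
For every prime $p$, every spinal group with one active position acting on the $p$-regular rooted tree has subexponential growth.
\end{thm}
\begin{proof}
Suppose that $h^*>0$. Put $\theta=h^*/(3\dim B)$, and let $\eta\le1/2$ be given by Proposition \ref{prop:record}. After shifting the sequence $(\lambda_m)$, we may assume that $h_0\ge(1-\eta)h^*$. Take the process of Lemma \ref{lem:random}, and choose $m_0$ such that $e_m(\langle\lambda_m\rangle)\le\theta$ for $m\ge m_0$.

Let $\Lambda_m=\langle\lambda_{m_0},\dots,\lambda_m\rangle$. By \eqref{eq:record} and induction, $e_m(\Lambda_m)\le\theta\dim\Lambda_m$, since a new term $\theta$ is needed only when the dimension increases. For large $m$ we have $\Lambda_m=B^*$, and the record then determines $g_n$. Hence $h_0\le\theta\dim B=h^*/3$, a contradiction.
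\end{proof}

\section{Regular subgroups of GGS groups}\label{sec:regular}

From now on $p$ is odd, $G=\langle a,b\rangle$ is a GGS group, and $c=\sum_j\epsilon_j$.

\subsection{Germs}

For $g\in G$ and $\zeta\in O$, formula \eqref{eq:sections} shows that the sections of $g$ at all long prefixes of $\zeta$ equal a single power $b^{\phi_g(\zeta)}$. We have
\[\phi_{gg'}(\zeta)=\phi_g(\zeta)+\phi_{g'}(\zeta g).\]
The points where $\phi_g\neq0$ are the \emph{singular points} of $g$. They occur among the points $\xi_k$ of any word for $g$. The sum $\beta(g)=\sum_\zeta\phi_g(\zeta)$ is a homomorphism with $\beta(a)=0$ and $\beta(b)=1$. Checking on the conjugates of $b$, we find that
\begin{equation}\label{eq:alpha}
\alpha(g|_x)=\sum_{j\ne0}\epsilon_j\,\beta(g|_{x-j})\qquad\text{if }\alpha(g)=0.
\end{equation}

\begin{defn}
A subgroup $H\le G$ is \emph{regular} if $\phi_g(\zeta)=0$ whenever $g\in H$ fixes $\zeta\in O$.
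\end{defn}

If $H$ is regular, so is every $H_v$.

\begin{lemma}\label{lem:infinite}
Let $g\in G$.
\begin{enumerate}
\item If $g\ne1$, $\alpha(g)=0$ and $\langle g\rangle$ is regular, then some singular point of $g$ has an infinite $g$-orbit.
\item If $\xi\in O$ has an infinite $g$-orbit, then $\langle g\rangle_v$ contains a transitive element for every sufficiently long prefix $v$ of $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that all singular points have finite orbits. By regularity, $\phi_g$ sums to zero on each orbit. So $\beta(g|_v)=0$ for every vertex $v$ fixed by $g$. By \eqref{eq:alpha}, if $g$ fixes level $m\ge1$, it also fixes level $m+1$. Hence $g=1$.

(2) For a prefix $v$ of $\xi$, let $q_v$ be the length of its orbit and put $u_v=g^{q_v}|_v$. There are finitely many singular points. So, for $v$ long enough, every singular point with a prefix in the orbit of $v$ has a prefix in the orbit of each prefix of $\xi$.

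Let $v$ be this long, let $vx$ be the next prefix, and suppose that $\alpha(u_v)=0$. The children of $v$ then lie in different orbits, so $\beta(u_v|_{x'})=0$ for $x'\ne x$. By \eqref{eq:alpha}, $\alpha(u_{vx})=0$. By induction the orbit lengths stay constant along $\xi$, which is a contradiction. Thus $q_{vx}=pq_v$ for all long prefixes, and $u_v$ is transitive.
\end{proof}

\subsection{Regular subgroups containing transitive elements}

Suppose that $c\neq0$. Call $K\le G$ \emph{balanced} if $\alpha=c\beta$ on $K_v$ for every vertex $v$, the root included. Call $K$ \emph{flat} if the groups $K_v$ are abelian for all $v$ on some level.

Both properties pass to subgroups, to conjugates and to the groups $K_v$, and $K$ is flat if all the $K_x$, $x\in\F_p$, are. In a balanced group, an element $u$ with $\alpha(u)\ne0$ is transitive, because $\beta(u^p|_x)=\beta(u)\ne0$.

\begin{lemma}\label{lem:flat}
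If $\epsilon$ is not constant and $c\ne0$, every finitely generated balanced subgroup of $G$ is flat.
\end{lemma}
\begin{proof}
A \emph{diagram} is a finite connected graph whose oriented edges carry labels $a^{-x}b^ea^y$ with $e\ne0$, opposite orientations carrying inverse labels. Its group consists of the products along closed paths at a base vertex, and is well defined up to conjugacy.

Given an $\F_p$-valued function $F$ on the vertices, we may replace the label $s$ of each edge $P\to Q$ by $a^{F(P)}sa^{-F(Q)}$. This only conjugates the group. If the group is balanced, we may therefore allow labels in $A$ and eliminate them: such an edge is either a loop, whose label must be trivial, or it can be given the trivial label and contracted. Every finitely generated balanced group thus has a diagram.

Suppose that the lemma fails. Among the diagrams of balanced groups that are not flat, call \emph{minimal} those with the least number $E$ of edges. Let $\Delta$ be minimal, with group $K$. It has no vertex of degree $1$.

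\smallskip
\emph{Step 1: the cover.} Let $\tilde\Delta$ have vertices $(P,z)$ with $z\in\F_p$. For each edge $P\to Q$ with label $s$, it has edges $(P,z)\to(Q,zs)$ with labels $s|_z$. The groups of its components are the $K_z$. An edge labelled $a^{-x}b^ea^y$ has exactly one lift whose label is not in $A$, namely $(P,x)\to(Q,y)$, labelled $b^e$. We call this lift \emph{marked}.

At a vertex of degree $2$, the marked lifts of the two edges do not meet the fibre over that vertex at the same point. Otherwise the product of the two labels would have length at most $1$, and we could merge the edges.

If $\alpha$ vanished on $K$, then $\tilde\Delta$ would consist of $p$ copies of $\Delta$. One of them would have a group that is not flat, so by minimality all its edges would be marked. Its group would then lie in $\langle b\rangle$, which is absurd. Thus $\alpha$ does not vanish on $K$, and $\tilde\Delta$ is connected. Eliminating the unmarked edges of $\tilde\Delta$ gives another minimal diagram $\Delta'$.

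\smallskip
\emph{Step 2: every minimal diagram has first Betti number $2$.} The Betti number is at least $2$, since $K$ is not cyclic. Suppose that it is larger. A spanning tree provides generators $u_1,u_2,\dots$ of $K$, and we may assume that $u=u_1$ is transitive. Each $\langle u,u_i\rangle$ has a smaller diagram, so there is a level $m$ on which all the groups $\langle u,u_i\rangle_v$ are abelian.

Given $i$ and $v$ on this level, choose $n$ such that $u_iu^{-n}$ fixes $v$. This element commutes with $u^{p^m}$ below $v$, hence so does $u_i$. Thus $u^{p^m}$ is central in $K$. Each $K_v$ with $|v|=m$ then centralises a transitive element and is abelian, a contradiction.

\smallskip
\emph{Step 3: every minimal diagram consists of two loops at one vertex.} By Step 2, $\Delta$ is a subdivided figure eight, dumbbell or theta graph. Call \emph{arcs} its maximal paths whose inner vertices have degree $2$. By Step 1, an arc with more than one edge has at least two lifts containing marked edges.

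Forgetting the unmarked edges maps the cycle space of $\tilde\Delta$ to that of $\Delta'$, which has dimension $2$. Hence:
\begin{itemize}
\item[($*$)] there is no sequence of three cycles of $\tilde\Delta$, each containing a marked edge that is not on the previous ones.
\end{itemize}
In particular:
\begin{itemize}
\item[($**$)] if a cycle of $\tilde\Delta$ contains a marked edge, visits all lifts of the branch vertices, and uses no lift of a given arc, then this arc is a single edge.
\end{itemize}
Indeed, two marked lifts of the arc could otherwise be closed up along the cycle, contradicting ($*$).

Suppose that $\Delta$ is a figure eight or a dumbbell. A closed arc with $\alpha=0$ also has $\beta=0$, so it has more than one edge. Two of its lifts are then disjoint cycles containing marked edges, and the other closed arc provides a third cycle, contradicting ($*$). So the lifts of each closed arc form a single cycle. In the dumbbell, a third cycle through a marked lift of the bridge contradicts ($*$). In the figure eight, ($**$) gives $E=2$, as required.

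It remains to exclude the theta graph. Let its arcs run from $P$ to $Q$, with products $s_1,s_2,s_3$, and put $\alpha_i=\alpha(s_i)$. These values are not all equal, so we may assume that $\alpha_3\ne\alpha_1,\alpha_2$. The lifts of two arcs with different values form a single cycle. By ($**$), the first two arcs are single edges.

If $\alpha_1=\alpha_2$, then $\beta(s_1)=\beta(s_2)$, while $s_1\ne s_2$ by minimality. Their marked lifts then start at different points, and lie on two disjoint cycles of length $2$. A cycle through the lifts of the third arc contradicts ($*$). So the $\alpha_i$ are distinct, and ($**$) gives $E=3$.

By the same analysis, $\Delta'$ is a theta graph with three edges. Thus the unmarked edges split $\tilde\Delta$ into two components, joined by each of the marked edges. Let $U,V\subseteq\F_p$ be the traces of one component over $P$ and $Q$. For each $i$, the sets $U+\alpha_i$ and $V$ differ in exactly one point. Choosing the component suitably, we have
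\[|V|=|U|+1,\qquad U+\{\alpha_1,\alpha_2,\alpha_3\}\subseteq V.\]
The Cauchy--Davenport inequality gives $U=\emptyset$ or $V=\F_p$, so the three marked edges have a common endpoint. Then $K$ is generated, up to conjugacy, by two elements of length at most $1$: either $s_2s_1^{-1},s_3s_1^{-1}$ or $s_1^{-1}s_2,s_1^{-1}s_3$. This contradicts $E=3$.

\smallskip
\emph{Step 4: two loops.} Let the labels be $s_i=a^{-x_i}b^{e_i}a^{y_i}$ for $i=1,2$, so that $y_i-x_i=ce_i\ne0$. Put $\epsilon_0=-c$. The lift from $z+x_i$ to $z+y_i$ has a label on which $\alpha-c\beta$ equals $e_i\epsilon_z$. As $\alpha-c\beta$ vanishes on closed paths of $\tilde\Delta$, there is a function $F\colon\F_p\to\F_p$ with
\begin{equation}\label{eq:F}
\frac{F(z+y_i)-F(z+x_i)}{y_i-x_i}=\frac{\epsilon_z}c\qquad(z\in\F_p,\ i=1,2).
\end{equation}
Changing labels by $F$ makes all unmarked labels trivial. So the labels of $\Delta'$ are $a^{F(x_i)}b^{e_i}a^{-F(y_i)}$.

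View $F$ as a polynomial of degree less than $p$. Since $\epsilon$ is not constant, $\deg F\ge2$. The left side of \eqref{eq:F} is
\[F'(z)+\tfrac12(x_i+y_i)F''(z)+\tfrac16(x_i^2+x_iy_i+y_i^2)F'''(z)+\cdots,\]
where the sum stops at the derivative of order $\deg F$. The derivatives occurring in it are linearly independent. Therefore $x_1+y_1=x_2+y_2$.

If $\deg F\ge3$, the next term gives $x_1y_1=x_2y_2$. If $\deg F=2$, apply the equality of sums to the minimal diagram $\Delta'$. It reads $F(x_1)+F(y_1)=F(x_2)+F(y_2)$, which again gives $x_1y_1=x_2y_2$. In both cases $\{x_1,y_1\}=\{x_2,y_2\}$, so $s_2=s_1^{\pm1}$ and $K$ is cyclic. This is a contradiction.
\end{proof}

We will use two known facts about a GGS group with non-constant defining vector. It is a branch group \cite{FZ}, and all its maximal subgroups are normal of index $p$ \cite[Theorem 1.1]{FT}. As $G$ is generated by $a$ and $b$, it follows that a subgroup mapped onto $\F_p^2$ by $(\alpha,\beta)$ is equal to $G$.

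\begin{prop}\label{prop:commute}
Suppose that $\epsilon$ is not constant. If two transitive elements $u,u'\in G$ generate a regular subgroup, then $u^{p^m}$ and $u'^{\,p^m}$ commute for all large $m$.
\end{prop}
\begin{proof}
Let $H=\langle u,u'\rangle$, and let $v$ be a vertex other than the root. By \eqref{eq:alpha}, the transitive element $u^{p^{|v|}}|_v\in H_v$ satisfies $\alpha=c\beta\ne0$. In particular $c\ne0$. If some element of $H_v$ had $\alpha\neq c\beta$, then $H_v$ would be $G$. This is impossible, since $H_v$ is regular and $b$ fixes its singular point $o$.

So each $H_x$, $x\in\F_p$, is finitely generated and balanced. By Lemma \ref{lem:flat}, $H$ is flat. Its stabiliser of a deep enough level $m$ is then abelian, and contains both powers.
\end{proof}

\section{Growth of GGS groups}\label{sec:GGS}

\subsection{The constant vector}

All non-zero constant vectors define the same group. The following argument is based on the description of a walk by stacks of instructions, as in \cite{DF}.

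\begin{prop}\label{prop:free}
If $\epsilon=(1,\dots,1)$, the $p-1$ elements $u_e=b^{-e}a^e$, $e\neq0$, freely generate a free monoid.
\end{prop}
\begin{proof}
For $g\in G$ and $z\in\F_p$, put $g\langle z\rangle=a^{-z}\,g|_z\,a^{zg}$. Then
\[(gg')\langle z\rangle=g\langle z\rangle\, g'\langle zg\rangle,\qquad u_e\langle0\rangle=u_e,\qquad u_e\langle z\rangle=1\quad(z\neq0).\]
So for a word $w=u_{e_1}\cdots u_{e_n}$, the element $w\langle z\rangle$ is represented by the subword $w_z$ formed by the letters $u_{e_k}$ with $e_1+\dots+e_{k-1}=-z$.

The subwords determine $w$: once $e_1,\dots,e_{k-1}$ are known, the next letter is the first unused letter of $w_{-e_1-\dots-e_{k-1}}$. Consecutive letters go to different subwords, so each $w_z$ has at most $\lceil n/2\rceil$ letters.

Words with at most one letter are distinguished by $\alpha$. If two words with at most $n\ge2$ letters represent the same element, so do their respective subwords. These coincide by induction, and hence so do the words.
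\end{proof}

\subsection{Almost invariant functions}

For the rest of the paper, $\epsilon$ is not constant. We will describe the future of a random geodesic by the function giving the conditional probability that each point belongs to its inverted orbit. These functions carry little information, and the geodesic transports them into one another up to a small error in $\ell^2$. We first show that few elements can do this.

Let $\FF=[0,1]^O$, a compact metrisable space. For $f\in\FF$, define $fg$, $f|_v$ and $\tau f$ by
\[(fg)(\zeta g)=f(\zeta),\qquad f|_v(\zeta)=f(v\zeta),\qquad \tau f=f|_0.\]
Then $(fg)|_{vg}=f|_v\,g|_v$. We write $\|\cdot\|$ for the norm of $\ell^2(O)$, and $f\sim f'$ if $\|f-f'\|<\infty$.

A point $\zeta\in O$ is \emph{$f$-rigid} if $f|_v\,b\not\sim f|_v$ for all long prefixes $v$ of $\zeta$. The sections of $g$ at these prefixes are powers of $b$. So if $fg\sim f'$, then $\zeta$ is $f$-rigid exactly when $\zeta g$ is $f'$-rigid. Put
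\[C(f,f')=\{g\in G\mid fg\sim f'\text{ and all singular points of $g$ are $f$-rigid}\}.\]
These sets are compatible with products and inverses, and $g\in C(f,f')$ implies $g|_v\in C(f|_v,f'|_{vg})$. The group $C(f)=C(f,f)$ is regular. Indeed, if $g\in C(f)$ fixed a singular point $\zeta$, we would have $f|_v\,b^{\phi_g(\zeta)}\sim f|_v$ for its long prefixes, contradicting rigidity.

Let $\TT_d$ be the Borel set of those $f$ for which $C(f)$ contains a transitive element of length at most $d$, and let $\TT=\bigcup_d\TT_d$. If $C(f,f')$ is not empty, then $f\in\TT$ exactly when $f'\in\TT$. Since $\ell(u^p|_0)\le\ell(u)$ for transitive $u$, we have $\tau\TT_d\subseteq\TT_d$.

\begin{defn}
A function $f\in\FF$ is \emph{good} if $o$ is $f$-rigid and, for all $d$ and $m$, $\tau^mf\in\TT_d$ implies $f\in\TT_d$.
\end{defn}

Given integers $L,M$, sets $U_1,U_2\subseteq\FF$ and $z,z'\in\FF$, let $\Gamma(z,z')$ be the set of products $g=t_1\cdots t_na^i$, with $t_k\in S$ and $1\le n\le L$, such that:
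\begin{itemize}
\item $\|zg-z'\|\le M$;
\item there are $f_1,\dots,f_n\in U_2$, at least one of them in $U_1$, with $\|zt_1\cdots t_k-f_k\|\le M$ for all $k$.
\end{itemize}

\begin{prop}\label{prop:few}
For every $d$ there is a polynomial $Q$ with the following property. Let $K_1,K_2$ be compact sets of good functions, with $K_1$ disjoint from $\TT\setminus\TT_d$. Then for all $L,M$ there are open sets $U_i\supseteq K_i$ such that $|\Gamma(z,z')|\le Q(L)$ for all $z,z'\in\FF$.
\end{prop}
\begin{proof}
It suffices to prove the bound for $U_i=K_i$. Indeed, suppose that it fails along neighbourhoods shrinking to $K_1$ and $K_2$. There are finitely many words of length at most $L$, so we can pass to a subsequence along which the words are fixed and $z$, $z'$ and all the $f_k$ converge. The inequalities pass to the limit by Fatou's lemma, and the bound fails for $U_i=K_i$.

So let $U_i=K_i$. Consider $g=t_1\cdots t_na^i\in\Gamma(z,z')$, and put $f_0=z$. The only singular point of $t_k$ is sent to $o$, which is $f_k$-rigid. Hence $t_k\in C(f_{k-1},f_k)$, and $g\in C(z,z')$.

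\smallskip
\emph{Case 1: $z\notin\TT$.} We show that $\alpha$ is injective on $\Gamma(z,z')$. Suppose that $g\ne g'$ have the same image, and put $u=gg'^{-1}\in C(z)$. By Lemma \ref{lem:infinite}(1), $u$ has a singular point $\xi$ with an infinite orbit. Since $\phi_g(\xi)=\phi_u(\xi)+\phi_{g'}(\xi u)$, either $\xi$ is singular for $g$ or $\xi u$ is singular for $g'$. By symmetry we may assume the former, so that $\xi t_1\cdots t_k=o$ for some $k$.

By Lemma \ref{lem:infinite}(2), $z|_v\in\TT$ for a long prefix $v$ of $\xi$. As $(t_1\cdots t_k)|_v\in C(z|_v,\tau^{|v|}f_k)$, we get $\tau^{|v|}f_k\in\TT$. Since $f_k$ is good, $f_k\in\TT$, and so $z\in\TT$. This is a contradiction, and thus $|\Gamma(z,z')|\le p$.

\smallskip
\emph{Case 2: $z\in\TT$.} Then all the $f_k$ lie in $\TT$, and one of them lies in $\TT_d$. So each $C(f_k)$ contains a conjugate $wuw^{-1}$ of a transitive element $u$ of length at most $d$, with $w\in G$. For large $m$ we have $w|_{0^m}\in\langle b\rangle$, and the section of $wu^{p^m}w^{-1}$ at $0^m$ has length at most $d+2$. Hence $\tau^mf_k\in\TT_{d+2}$, and $f_k\in\TT_{d+2}$ by goodness. Choose a transitive $u_k\in C(f_k)$ of length at most $d+2$.

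The elements $u_k$ and $t_{k+1}u_{k+1}t_{k+1}^{-1}$ lie in the regular group $C(f_k)$. By Proposition \ref{prop:commute}, their $p^m$-th powers commute. Only finitely many pairs can occur, so we can choose $m$ depending only on $d$. Put
\[w_k=(t_2\cdots t_k)\,u_k^{p^m}\,(t_2\cdots t_k)^{-1}.\]
Each $w_k$ fixes level $m$, has transitive sections there, and commutes with $w_{k+1}$. Centralisers of transitive elements are abelian, so $w_1$ commutes with $w_n$.

There are boundedly many choices, in terms of $d$, for $t_1$, $a^i$, $u_1$, $u_n$ and the action of $\bar g=t_2\cdots t_n$ on level $m$. Fix them. For $|v|=m$, the section $\bar g|_v$ conjugates a known transitive element into the centraliser of another known transitive element. In the associated $\ZZ_p$-coordinates it is an affine map, so it is determined by the images of $o$ and $oa$.

Now $\bar g|_v$ has length at most $L$, so its sections on level $\lceil\log_2L\rceil+1$ have length at most $1$. The two images therefore have only zero digits beyond position $\lceil\log_2L\rceil+3$. This leaves polynomially many choices, in terms of $L$, for each of the $p^m$ sections.
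\end{proof}

\subsection{Predicting the inverted orbit}

Suppose, towards a contradiction, that $h=h_0>0$, and let $(s_k)$ be the process of Lemma \ref{lem:random}. Since $h^*=h$, almost surely all its subwords are separated.

The \emph{$L$-leaves} of an interval $I$ are the minimal vertices $v$ with $n_I(v)\le L$. For $k\in I$, let $m_I^L(k)$ be the level of the $L$-leaf below which $k$ lies. By \eqref{eq:half}, the vertices with $2^iL\le n_I(v)-1<2^{i+1}L$ are pairwise incomparable. Summing over $i$, and using \eqref{eq:half} once more for the second estimate, we get
\begin{equation}\label{eq:tree}
\#\{v\mid n_I(v)>L\}\le2|I|/L,\qquad 0\le m_I^1(k)-m^L_I(k)\le\lceil\log_2L\rceil.
\end{equation}

Let $D_j$ be the expected average of $m^1_I(k)$ over an interval $I$ of length $2^j$. Since $\sum_{k\in I}p^{-m_I^1(k)}\le1$, convexity gives $D_j\ge j\log_p2$. Put $c_0=\frac12\log_p2$. For every $J\geq1$, there are thus infinitely many $j_0$ satisfying the first condition below. We fix $j_0\ge J$ such that, with $N=2^{j_0+J}$,
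\begin{equation}\label{eq:scale}
D_{j_0+J}-D_{j_0}\ge c_0J,\qquad H_n\le hn+8^{-J}N\quad\text{for all }n\le N.
\end{equation}

We now work with the word $s_1\cdots s_N$. For $0\le k\le N$ and $\zeta\in O$, put
\[Y_k(\zeta)=\PP\big(\zeta\in\{\xi_{k+1},\dots,\xi_N\}\mid s_1,\dots,s_k\big).\]
The word is separated, so $Y_k$ vanishes at $\xi_1,\dots,\xi_k$. Moreover,
\[X_k=Y_k+\one_{\{\xi_1,\dots,\xi_k\}}\]
is a martingale in $\ell^2(O)$ with $\|X_N\|^2=N$.

If $k$ lies below $v$, put $f_{k,v}=(Y_kg_k)|_{vg_k}=\tau^{|v|}(Y_kg_k)$. Let $\mathcal P$ be the set of pairs $(k,v)$ such that $k$ lies below $v$ and $2\le n(v)\le4^J$. Define a measure on $\FF$ by
\[\mu_J=\frac1{JN}\,\EE\sum_{(k,v)\in\mathcal P}\delta_{f_{k,v}}.\]
For each $k$, the vertices $v$ with $(k,v)\in\mathcal P$ are consecutive prefixes of $\xi_k$. By \eqref{eq:half} there are at most $2J$ of them. So $\mu_J$ has mass at most $2$, and differs from $\tau_*\mu_J$ by at most $2/J$ in total variation. Let $\mu$ be a weak limit of a subsequence of $(\mu_J)$. It is a finite $\tau$-invariant measure. From now on, $J$ runs through this subsequence.

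Let $k\in I$ lie below a child $w$ of $v$. We say that $k$ is \emph{useful at $v$}, relative to $I$, if for some $j\neq0$ with $\epsilon_j\ne0$ there are indices $k'<k<k''$ in $I$ with $k'$ and $k''$ below $w+j$.

\begin{lemma}\label{lem:useful}
For every $q\geq0$ there is a constant $C_q$ with the following property. In a separated word, at most $(1-1/p)^qn_I(v)+C_q$ indices $k\in I$ below $v$ are useful at none of the prefixes of $\xi_k$ of lengths $|v|,\dots,|v|+q-1$.
\end{lemma}
\begin{proof}
Take two consecutive indices of $I$ below a child $w'$ of $v$. By \eqref{eq:merge} and \eqref{eq:sections}, there is an index between them lying below $w'-j$, for some $j$ with $\epsilon_j\ne0$. That index is useful at $v$. There are at least $n_I(v)-p$ such pairs, and each index serves at most $p-1$ of them. So at most $(1-1/p)n_I(v)+1$ indices are not useful at $v$.

Below a given child, the indices that are not useful at $v$ are those outside a union of at most $p-1$ intervals. Altogether they form at most $p^2$ disjoint sets, each consisting of all the indices of some interval $I'\subseteq I$ below some child. An index useful relative to $I'$ is useful relative to $I$. Induction on $q$ gives the lemma, with $C_0=0$ and $C_q=1+p^2C_{q-1}$.
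\end{proof}

\begin{lemma}\label{lem:good}
For the measure $\mu$, almost every $f$ is good.
\end{lemma}
\begin{proof}
The sets $\TT_d\subseteq\tau^{-m}\TT_d$ have the same finite measure, which gives the second condition of goodness. For the first, put
\[\rho(f)=\max\big\{|f(jxo)-f(jx'o)|\ \big|\ j\neq0,\ \epsilon_j\ne0,\ x,x'\in\F_p\big\}.\]
When $\epsilon_j\ne0$, the element $b$ permutes the $p$ points $0^mjxo$ cyclically. So $o$ is $f$-rigid unless $\rho(\tau^mf)\to0$. Consider the open set
\[V=\{f\mid\rho(\tau^if)<\delta\text{ for }0\le i<q\}.\]
If $\rho(\tau^mf)\to0$, then $\tau^mf\in V$ for all large $m$. By invariance and Fatou's lemma, the set of such $f$ has measure at most $\mu(V)$. It therefore suffices to show that
\begin{equation}\label{eq:V}
\mu(V)\le2(1-1/p)^q+2qp^2\delta.
\end{equation}

We count the pairs $(k,v)\in\mathcal P$ with $f_{k,v}\in V$. By Lemma \ref{lem:useful} and \eqref{eq:tree}, there are at most $2(1-1/p)^qJN+2C_qN$ pairs for which $k$ is useful at none of the $q$ prefixes starting with $v$.

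For any other pair, let $k$ be useful at such a prefix $v'$, with corresponding sibling $w+j$. Between two consecutive indices below $w+j$, the sections at this vertex lie in $A$. So the last index $k'<k$ and the first index $k''>k$ below it are such that $\xi_{k'}g_k$ and $\xi_{k''}g_k$ have the form $0^{|v'|}jxo$.

The first fact shows that $f_{k,v'}(jxo)=0$ for some $x$. Since $f_{k,v}\in V$, all $p$ of these values are less than $\delta$. The second fact holds for any continuation of $s_1\cdots s_k$ having a later index below $w+j$. So the event that some index of $(k,N]$ lies below $w+j$ has occurred, although its conditional probability given $s_1,\dots,s_k$ was less than $p\delta$.

We also have $2\le n_{[1,k]}(v')\le4^J$. For each $k$, this restricts $v'$ to at most $2J$ vertices, which are determined by $s_1,\dots,s_k$. The expected number of triples $(k,v',j)$ as above is therefore at most $2JN\cdot p\cdot p\delta$, and each triple accounts for at most $q$ pairs. Dividing by $JN$ and using $\mu(V)\le\liminf\mu_J(V)$, we obtain \eqref{eq:V}.
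\end{proof}

\subsection{The growth of GGS groups}

\begin{thm}\label{thm:GGS}
Let $p$ be an odd prime and $G$ a GGS group acting on the $p$-regular rooted tree. If its defining vector is constant, then $G$ has exponential growth. Otherwise, $G$ has intermediate growth. In particular, the Gupta--Sidki $p$-groups have intermediate growth.
\end{thm}
\begin{proof}
The constant case is Proposition \ref{prop:free}. In the other case $G$ is branch, hence not virtually nilpotent, and its growth is not polynomial by Gromov's theorem \cite{Gromov}. It remains to contradict the assumption $h>0$. We will find an interval whose product can be described, given a little information, with entropy less than $h$ per letter.

\smallskip
\emph{Step 1: constants.} Choose $q_0\geq1$ with $2^{2-q_0}\le c_0/2$, and put $\kappa=c_0/(3q_0)$. By Lemma \ref{lem:good} and inner regularity, there are an integer $d$ and a compact set $K_1$ of good functions, disjoint from $\TT\setminus\TT_d$, with $\mu(\FF\setminus K_1)<\kappa/8$. Let $Q$ be given by Proposition \ref{prop:few}. Note that $Q$ does not depend on $L$.

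Let $L$ be a large integer, to be specified in Step 5. Choose a compact set $K_2$ of good functions with $\mu(\FF\setminus K_2)<\kappa/(16L)$, and an integer $M$ with $28L/M^2<\kappa/8$. Let $U_1,U_2$ be given by Proposition \ref{prop:few}. Finally, let $J\to\infty$. From now on, ``leaf'' means $L$-leaf.

\smallskip
\emph{Step 2: many leaves are refined at the next scale.} For $j_0\le j\le j_0+J$, divide $[1,N]$ into consecutive \emph{blocks} of length $2^j$. Write $m_j(k)=m_I^L(k)$, where $I$ is the block of length $2^j$ containing $k$. For $j<j_0+J$, put $\Delta_j(k)=m_{j+1}(k)-m_j(k)\ge0$. By \eqref{eq:tree} and \eqref{eq:scale},
\[\EE\sum_{k,j}\Delta_j(k)\ge\big(c_0J-\lceil\log_2L\rceil\big)N.\]

If $\Delta_j(k)>q$, then by \eqref{eq:half} the leaf of $I$ above $k$ has more than $2^qL$ indices of the doubled block below it. There are at most $2|I|/(2^qL)$ such leaves, so this happens for at most $2^{1-q}|I|$ indices of $I$. Hence
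\[\sum_k\Delta_j(k)\le q_0\,\#\{k\mid\Delta_j(k)>0\}+2^{2-q_0}N.\]
For large $J$, the expected number of pairs $(k,j)$ with $\Delta_j(k)>0$ is thus at least $\kappa JN$. Associate to such a pair the pair $(k,v)$, where $v$ is the prefix of $\xi_k$ of length $m_j(k)$. This assignment is injective, and $n(v)>L$.

\smallskip
\emph{Step 3: approximate predictions.} Let $I=(k_0,k_1]$ be a block. For $i=0,1$, take $2^J$ samples of the suffix $s_{k_i+1}\cdots s_N$ from its conditional law given $s_1,\dots,s_{k_i}$. All samples are conditionally independent given the whole word. Let $Z_i$ be the average of the corresponding indicator functions of $\{\xi_{k_i+1},\dots,\xi_N\}$. Then
\[\EE\|Z_i-Y_{k_i}\|^2\le2^{-J}N\le|I|.\]

The functions $z_i=Z_ig_{k_i}$ depend only on the samples. By \eqref{eq:scale}, the mutual information between one sample and the whole word is $H_{k_i}+H_{N-k_i}-H_N\le2\cdot8^{-J}N$. By conditional independence, the information in all the samples is at most the sum of these terms, which is at most $4\cdot2^{-J}|I|$. Writing $g_I=g_{k_0}^{-1}g_{k_1}$, we conclude that
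\begin{equation}\label{eq:lower}
H(g_I\mid z_0,z_1)\ge(h-4\cdot2^{-J})\,|I|.
\end{equation}

Define a function on $O$ by
\[W_I=|Z_0-Y_{k_0}|+|Z_1-Y_{k_1}|+\max_{k\in I}|X_k-X_{k_0}|+\one_{\{\xi_k\mid k\in I\}}.\]
It bounds $|Z_0-Z_1|$, and also $|Z_0-Y_k|$ for all $k\in I$. Doob's inequality, applied at each point of $O$, gives
\[\EE\|W_I\|^2\le4\big(3|I|+4\,\EE\|X_{k_1}-X_{k_0}\|^2\big).\]
Martingale increments are orthogonal and $\|X_N\|^2=N$. So the sum of $\EE\|W_I\|^2$ over the blocks of a given length is at most $28N$.

\smallskip
\emph{Step 4: many leaves are predictable.} Call a leaf $v$ of $I$ \emph{predictable} if
\begin{itemize}
\item $\|W_I\one_{vO}\|\le M$;
\item $f_{k,v}\in U_2$ for all $k\in I$ below $v$;
\item $f_{k,v}\in U_1$ for at least one such $k$.
\end{itemize}
In that case the section word of $I$ at $vg_{k_0}$, together with the functions $f_{k,v}$, shows that
\begin{equation}\label{eq:list}
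g_I|_{vg_{k_0}}\in\Gamma\big(z_0|_{vg_{k_0}},\,z_1|_{vg_{k_1}}\big).
\end{equation}

We discard four kinds of pairs $(k,v)$ among those found in Step 2.
\begin{enumerate}
\item Those with $n(v)>4^J$. Each of the at most $2^{J+1}$ blocks contributes at most $4^{-J}LN$ of them, for a total of $o(JN)$. The remaining pairs belong to $\mathcal P$.
\item Those with $f_{k,v}\notin U_1$. Their expected number is at most $\mu_J(\FF\setminus U_1)JN$.
\item Those with $f_{k',v}\notin U_2$ for some $k'$ below $v$ in the same block. Then $k$ is fewer than $L$ places from $k'$ in the list of indices below $v$. Their expected number is at most $2L\mu_J(\FF\setminus U_2)JN$.
\item Those with $\|W_I\one_{vO}\|>M$. Their expected number is at most $28LJN/M^2$, by Step 3.
\end{enumerate}
As $U_i$ is open, $\limsup\mu_J(\FF\setminus U_i)\le\mu(\FF\setminus K_i)$. By Step 1, for large $J$ at least $\kappa JN/2$ pairs remain on average, and their leaves are predictable. Consequently, there is a block $I$ in which the expected number of indices below predictable leaves is at least $\kappa|I|/2$.

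\smallskip
\emph{Step 5: encoding.} We describe $g_I$ for this block, given $z_0$ and $z_1$. First we give the finite tree formed by the leaves of $I$ and their ancestors, translated by $g_{k_0}$. At each inner vertex we give the value of $\alpha$ on the section of $g_I$. At each leaf we give the count $n_I$, and say whether the leaf is predictable. By \eqref{eq:tree} the tree has $O(|I|/L)$ vertices, so these data have entropy $O(|I|\log L/L)$. They determine the image under $g_I$ of each translated leaf.

By \eqref{eq:list}, there remain at most $Q(L)$ possibilities for the section at a predictable leaf. At any other leaf $v$ there are at most $\gamma_0(n_I(v))\le e^{hn_I(v)+\chi(L)}$, where
\[\chi(L)=\max_{n\le L}\big(\log\gamma_0(n)-hn\big)=o(L).\]
Therefore
\[H(g_I\mid z_0,z_1)\le\Big(1-\frac\kappa2\Big)h|I|+O\Big(\frac{\log L+\log Q(L)+\chi(L)}L\Big)|I|,\]
where the implied constant depends only on $p$. Choose $L$ in Step 1 so that the last term is at most $\kappa h|I|/4$. For large $J$ this contradicts \eqref{eq:lower}. Hence $h=0$.
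\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar02} L.~Bartholdi, \emph{Groups of intermediate growth}, preprint (2002), arXiv:math/0201293.

\bibitem{BE} L.~Bartholdi and A.~Erschler, \emph{Growth of permutational extensions}, Invent. Math. 189 (2012).

\bibitem{BGS} L.~Bartholdi, R.~Grigorchuk and Z.~\v{S}uni\'k, \emph{Branch groups}, Handbook of Algebra, vol.~3, North-Holland, 2003.

\bibitem{BP} L.~Bartholdi and F.~Pochon, \emph{On growth and torsion of groups}, Groups Geom. Dyn. 3 (2009), 525--539.

\bibitem{BS} L.~Bartholdi and Z.~\v{S}uni\'k, \emph{On the word and period growth of some groups of tree automorphisms}, Comm. Algebra 29 (2001).

\bibitem{DF} P.~Diaconis and W.~Fulton, \emph{A growth model, a game, an algebra, Lagrange inversion, and characteristic classes}, Rend. Sem. Mat. Univ. Politec. Torino 49 (1991).

\bibitem{Erschler} A.~Erschler, \emph{Boundary behavior for groups of subexponential growth}, Ann. of Math. 160 (2004).

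\bibitem{FG85} J.~Fabrykowski and N.~Gupta, \emph{On groups with sub-exponential growth functions}, J. Indian Math. Soc. 49 (1985).

\bibitem{FG91} J.~Fabrykowski and N.~Gupta, \emph{On groups with sub-exponential growth functions II}, J. Indian Math. Soc. 56 (1991), 217--228.

\bibitem{FZ} G.~A. Fern\'andez-Alcober and A.~Zugadi-Reizabal, \emph{GGS-groups: order of congruence quotients and Hausdorff dimension}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem{Francoeur} D.~Francoeur, \emph{On the subexponential growth of groups acting on rooted trees}, arXiv:1702.08047.

\bibitem{FT} D.~Francoeur and A.~Thillaisundaram, \emph{Maximal subgroups of non-torsion Grigorchuk--Gupta--Sidki groups}, Canad. Math. Bull. 65 (2022), arXiv:2005.02346.

\bibitem{Gri84} R.~Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

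\bibitem{Gri85} R.~Grigorchuk, \emph{Degrees of growth of $p$-groups and torsion-free groups}, Mat. Sb. 126 (1985).

\bibitem{Gromov} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{GS} N.~Gupta and S.~Sidki, \emph{On the Burnside problem for periodic groups}, Math. Z. 182 (1983).

\bibitem{Milnor} J.~Milnor, \emph{Problem 5603}, Amer. Math. Monthly 75 (1968).

\bibitem{Stallings} J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).

\bibitem{Sunic} Z.~\v{S}uni\'c, \emph{Hausdorff dimension in a family of self-similar groups}, Geom. Dedicata 124 (2007).

\bibitem{Walters} P.~Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.

\end{thebibliography}

\end{document}
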